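# Landau damping for the Vlasov–Poisson–Landau system at the critical Gevrey index, uniformly in the collision frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Vlasov–Poisson–Landau system with Coulomb collisions of small frequency $\nu$ on $\mathbb T^3\times\mathbb R^3$. We prove Landau damping, enhanced dissipation and the collisionless limit for perturbations of the Maxwellian of size independent of $\nu$, in the Gevrey class $e^{\lambda|\nabla|^s}$ for every $s\in[1/3,1)$. Bedrossian, Zhao and Zi needed $s>1/2$. They conjectured the range $s>1/3$ and raised the endpoint as a further problem. For $0<s<1/3$ we prove stability for perturbations of size $\nu^{(1-3s)/(3-3s)}$.

## 1. Introduction

Give $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ its normalized measure. The Vlasov–Poisson–Landau (VPL) system is
$$\partial_tF+v\cdot\nabla_xF+E[F]\cdot\nabla_vF=\nu Q(F,F),\qquad Q(g,f)=\nabla_v\cdot\big((a*g)\nabla_vf-(b*g)f\big),$$
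where $a(v)=|v|^{-1}(I-v\otimes v/|v|^2)$ and $b=\nabla\cdot a=-2v/|v|^3$. We write $f_k(v)$ for Fourier coefficients in $x$ and $\hat f_k(\xi)=\int f_ke^{-i\xi\cdot v}dv$. The density and the field are
$$\rho_k[f]=\hat f_k(0),\qquad E_k[f]=-ik|k|^{-2}\rho_k[f]\quad(k\ne0),\qquad E_0[f]=0.$$

Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$, $F=\mu+h$ and $\mathcal Lh=Q(\mu,h)+Q(h,\mu)$. Then
$$\partial_th+v\cdot\nabla_xh+E[h]\cdot\nabla\mu=-E[h]\cdot\nabla_vh+\nu\mathcal Lh+\nu Q(h,h).\tag{1.1}$$
As usual, $F$ has the mass, momentum and energy of $\mu$:
$$\iint h=0,\qquad\iint vh=0,\qquad\iint|v|^2h+\int|E[h]|^2=0.\tag{1.2}$$
For a fixed $s\in(0,1)$ and an integer $j$, put
$$\|f\|_{\lambda;j}^2=\sum_{|\alpha|\le j}\sum_k\int e^{2\lambda|(k,\xi)|^s}|\partial_\xi^\alpha\hat f_k(\xi)|^2d\xi,\qquad f^\sharp(t,x,v)=f(t,x+tv,v).$$

**Theorem.** *Let $0<s<1$ and $0<\lambda_1<\lambda_0$, and let $m\ge9$, $J\ge2$ be integers. Set*
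$$\beta=\max\Big\{0,\frac{1-3s}{3-3s}\Big\}.$$
*There are $\epsilon_0,\nu_0,C>0$ with the following property. Let $0<\nu\le\nu_0$. If $s\ge1/3$, also allow $\nu=0$, with $\nu^\beta=1$. Let $h_{\rm in}$ be real and satisfy (1.2) and*
$$\epsilon:=\|h_{\rm in}\|_{\lambda_0;m+3J}\le\epsilon_0\nu^\beta .$$
*Then (1.1) has a unique global smooth solution $h=h^\nu$ with datum $h_{\rm in}$, and $F\ge0$ if $F(0)\ge0$. For all $t\ge0$:*

1. *(Landau damping.) $\|h^\sharp(t)\|_{\lambda_1;m}\le C\epsilon$ and $|E_k(t)|\le C\epsilon\,e^{-\lambda_1|(k,kt)|^s}$.*
2. *(Enhanced dissipation.) $\|\langle v\rangle^m\nabla_xh(t)\|_{L^2}\le C\epsilon\langle\nu t^3\rangle^{-J/2}$. If $\nu>0$, then $\|\langle v\rangle^mh(t)\|_{L^2}\to0$ as $t\to\infty$.*
3. *(Collisionless limit.) If $s\ge1/3$, then $\|(h^\nu-h^0)^\sharp(t)\|_{\lambda_1;m}\le C\epsilon\,\nu\langle t\rangle^3$.*

### Previous results

For $\nu=0$, nonlinear Landau damping is due to Mouhot and Villani [MV]. It holds for $s>1/3$ by [BMM, GNR] and for $s=1/3$ by Ionescu, Pausader, Wang and Widmayer [IPWW]. Plasma echoes obstruct uniform bounds at lower regularity [B, L2].

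For fixed $\nu>0$, stability of $\mu$ is due to Guo [G2]; see [CDL] for polynomial tails. Chaturvedi, Luk and Nguyen [CLN] proved uniform damping and enhanced dissipation for Sobolev data of size $\nu^{1/3}$. Zhao and Zi [ZZ] showed that this exponent is sharp. Lei, Liu, Xiao and Zhao [LLXZ] treated the non-cutoff Boltzmann analogue of [CLN].

The best result for VPL with data of size independent of $\nu$ is that of Bedrossian, Zhao and Zi [BZZ2]. It assumes $1/2<s<2/3$ (they note that the upper restriction can be relaxed) and Gaussian tails. It gives Gevrey decay of $E$ for $t\le\nu^{-1/2}$, polynomial decay afterwards, and the collisionless limit in $L^2$. In the remarks after their theorems, the authors conjecture the range $s>1/3$, call $s=1/3$ a challenging problem, and ask for the relation between regularity and size. That relation had been studied for Fokker–Planck collisions [L1, BZZ1], and the exponent $\beta$ appears in [BZZ1].

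### What is new

- The conjecture of [BZZ2] holds, including the endpoint $s=1/3$.
- For $0<s<1/3$, VPL is stable at size $\nu^\beta$, which is larger than $\nu^{1/3}$.
- The Gevrey bounds hold for all time, and polynomial velocity tails suffice.

Our conclusions are likewise in polynomially weighted norms. We do not prove that $\beta$ is optimal for $0<s<1/3$.

### Method

We start from the idea of [LLXZ, CLN]. One measures regularity with the commuting fields $\nabla_x$ and $Y=t\nabla_x+\nabla_v$, and keeps the collisional coercivity inside a velocity-weighted energy. Velocity moments are traded for enhanced dissipation, and the density is controlled by a Volterra equation.

Here we replace powers of $(\nabla_x,Y)$ by a weight in their symbols that absorbs the echoes. The Volterra equation is then needed for finitely many modes only, and no collisional semigroup estimate enters it. To make the weight compatible with $Q$, we cut velocity frequencies into balls of a large fixed radius. Since $Q$ commutes with translations, its $L^2$ estimates pass to the weighted norms.

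The weight adapts Alinhac's ghost weights [A] and the resonance weights of [BM, B]. The decomposition is that of modulation spaces. Lemma 1(a),(c) are variants of estimates in [CM], and the splitting in §6.1 goes back to Caflisch [Ca].

Constants may depend on $s,\lambda_0,\lambda_1,m,J$. They never depend on $\nu$, $\epsilon$, $t$, or on the parameters $T,L$ below.

## 2. The collision operator

Let $\langle\cdot,\cdot\rangle_j$ and $|\cdot|_j$ be the inner product and norm of $L^2(\langle v\rangle^{2j}dv)$. For $Z\in\mathbb C^3$ put $|Z|_v^2=\langle v\rangle^{-3}(|Z|^2+|v\times Z|^2)$. Define
$$|f|_{D_j}^2=|f|_{j-3/2}^2+\int\langle v\rangle^{2j}|\nabla f|_v^2\,dv,\qquad|f|_{D_j'}=\sup_{|\psi|_{D_j}\le1}|\langle f,\psi\rangle_j|.$$
The norms $\|\cdot\|_j$ and $\|\cdot\|_{D_j}$ include an $L^2$ norm in $x$. The translation $\mathsf T_{v'}f=f(\cdot-v')$ has norm at most $C\langle v'\rangle^C$ for each of the three velocity norms. This follows from $\langle v+v'\rangle\le2\langle v\rangle\langle v'\rangle$ and duality.

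We use three published facts.

**(F1)** [DL, G1] The matrix $\Sigma=a*\mu$ satisfies $\bar Z\cdot\Sigma(v)Z\approx|Z|_v^2$.

**(F2)** [DL, G1] Let $|f|_*^2=|\mu^{-1/2}f|_{D_0}^2+|\mu^{-1/2}f|_{-1/2}^2$. The operator $\mathcal L$ is symmetric and nonpositive in $\mathcal H=L^2(\mu^{-1}dv)$. Its form is bounded for $|\cdot|_*$, and
$$|f|_*^2\le-C(\mathcal Lf,f)_{\mathcal H}+C\Big|\int(1,v,|v|^2)f\Big|^2.$$

**(F3)** (Penrose stability of $\mu$; see [GNR].) For $k\neq0$, the solution of
$$\rho(t)+\int_0^t(t-t')e^{-|k|^2(t-t')^2/2}\rho(t')\,dt'=S(t)$$
satisfies $|\rho(t)|\le|S(t)|+C\int_0^te^{-c(t-t')}|S(t')|\,dt'$.

**Lemma 1.** *Let $j\ge2$.*

*(a) $|Q(g,f)|_{D_j'}\le C\big(|g|_7|f|_{D_j}+|\int g|\,|f|_j\big)$.*

*(b) If $R\ge1$ and $\hat g$ is supported in $B(R\zeta,R)$, then $|Q(g,f)|_{D_j'}\le C_R\langle\zeta\rangle^{-1}|g|_7(|f|_{D_j}+|f|_j)$.*

*(c) For some $c,N>0$, $\operatorname{Re}\langle Q(\mu,f),f\rangle_j\le-c|f|_{D_j}^2+N\int_{|v|\le N}|f|^2$. If $j\ge9$, the same holds with $\mathcal Lf$ in place of $Q(\mu,f)$.*

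*Proof.* (a) With $Z=\nabla\psi+2jv\langle v\rangle^{-2}\psi$ we have $\int\langle v\rangle^{2j}|Z|_v^2\le C|\psi|_{D_j}^2$ and
$$\langle Q(g,f),\psi\rangle_j=-\int\langle v\rangle^{2j}\big((a*g)\nabla f-(b*g)f\big)\cdot\bar Z.\tag{2.1}$$
For any vector $Z$, $\bar Z\cdot a(v-v')Z=|(v-v')\times Z|^2/|v-v'|^3$. This is at most $C\langle v'\rangle^5|Z|_v^2$ if $|v-v'|\ge1$. It is at most $C\langle v'\rangle^3|v-v'|^{-1}|Z|_v^2$ otherwise. By Cauchy–Schwarz in $v'$,
$$\bar Z\cdot(a*|g|)Z\le C|g|_7|Z|_v^2.\tag{2.2}$$
Since $a\ge0$, this bounds the first term in (2.1).

The second term is at most $C|(b*g)f|_{j+3/2}|\psi|_{D_j}$. Split $b=b^1+b^2$ with a smooth cutoff, so that $b^1\in L^{4/3}$ has compact support and $|\nabla b^2|\le C\langle v\rangle^{-3}$. Young's and Sobolev's inequalities give
$$\|\langle v\rangle^3b^1*g\|_{L^4}\le C|g|_3,\qquad\|\langle v\rangle^{j-3/2}f\|_{L^4}\le C|f|_{D_j}.$$
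The mean value theorem gives $|b^2*g-b^2\int g|\le C\langle v\rangle^{-3}|g|_7$. Since $|b^2|\le C\langle v\rangle^{-2}$, (a) follows.

(b) For $|\zeta|\le4$ use (a). The symbols $\hat a,\hat b$ are smooth away from $0$ and homogeneous of degrees $-2,-1$. For $|\zeta|\ge4$, all their derivatives are $O(|\zeta|^{-1})$ on $B(R\zeta,2R)$. Cutting them off to this ball gives kernels bounded by $C_R|\zeta|^{-1}\langle v\rangle^{-10}$. Hence $|a*g|+|b*g|\le C_R|\zeta|^{-1}\langle v\rangle^{-7}|g|_7$, and we conclude by (2.1).

(c) Since $a(v)v=0$, we have $Q(\mu,f)=\nabla\cdot(\Sigma(\nabla f+vf))$ and $\nabla\cdot(\Sigma v)=8\pi\mu$. Integration by parts and Young's inequality give
$$\operatorname{Re}\langle Q(\mu,f),f\rangle_j\le\int\langle v\rangle^{2j}\Big[-\tfrac12\Sigma\nabla f\cdot\nabla\bar f+\Big(4\pi\mu-j\frac{\Sigma v\cdot v}{\langle v\rangle^2}+2j^2\frac{\Sigma v\cdot v}{\langle v\rangle^4}\Big)|f|^2\Big].$$
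By (F1), the last coefficient is at most $-c\langle v\rangle^{-3}$ for large $|v|$. For $\mathcal L$, use also $|Q(f,\mu)|_{D_j'}\le C|f|_7$ and $j-3/2>7$. ∎

Let $H^n_j$ have the norm $\sum_{|\alpha|\le n}\|\partial_{x,v}^\alpha f\|_j$. Put $M=m+3J$.

**Lemma 2.** *There is $\epsilon_*>0$ such that the following holds for $0\le\nu\le1$. If $h_{\rm in}\in\bigcap_nH^n_M$ is real and $\sup_x|h_{\rm in}|_7\le\epsilon_*/2$, then (1.1) has a unique local solution that is continuous with values in every $H^n_M$. It continues as long as $\sup_x|h|_7\le\epsilon_*/2$ and $\|h\|_{H^5_7}$ stays bounded. It preserves (1.2) and the condition $F\ge0$.*

*Proof.* We iterate the map $g\mapsto h$ defined by
$$\partial_th+v\cdot\nabla_xh+E[g]\cdot\nabla_v(\mu+h)=\nu Q(\mu+g,h)+\nu Q(g,\mu),\qquad\sup_x|g|_7\le\epsilon_*.$$
By (F1) and (2.2), $a*(\mu+g)\ge0$. So this linear equation with smooth coefficients is solvable by vanishing viscosity.

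Apply $\partial^\alpha$ with $|\alpha|\le n$, where $n\ge5$. By Lemma 1(a),(c), the term $Q(\mu+g,\partial^\alpha h)$ contributes at most $-c\nu\|\partial^\alpha h\|_{D_M}^2+C\|\partial^\alpha h\|_M^2$ to the energy estimate. The other quadratic collision terms contribute at most
$$C\nu\big\||\partial^{\alpha'}g|_7\,(|\partial^{\alpha-\alpha'}h|_M+|\nabla_v\partial^{\alpha-\alpha'}h|_M)\big\|_{L^2_x}\|\partial^\alpha h\|_{D_M},\qquad\alpha'\ne0.$$
Put the factor with fewer derivatives in $L^\infty_x$, interpolate, and treat the field terms in the same way. This gives
$$\frac d{dt}\|h\|_{H^n_M}^2\le C_n(1+\|g\|_{H^5_7}^2)\|h\|_{H^n_M}^2+C_n(1+\|h\|_{H^5_M}^2)\|g\|_{H^n_7}^2.$$
The iterates are therefore bounded in every $H^n_M$ on a time interval determined by $\|h_{\rm in}\|_{H^5_M}$. The smallness condition persists for a short time, because $\partial_th$ is bounded in $L^\infty_xL^2(\langle v\rangle^{14}dv)$.

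The same estimate for differences, without derivatives, gives contraction in $\|\cdot\|_M$ and uniqueness. Taking $g=h$, first with $n=5$, gives the continuation criterion. The conservation laws follow by integration. Positivity follows from the maximum principle, since $Q(F,F)=(a*F):\nabla_v^2F+8\pi F^2$. ∎

## 3. Frequency packets

Fix $\varphi\in C_c^\infty(B(0,1))$ with $\int\varphi=1$. Let $R\ge1$, to be chosen in Lemma 5. **Until then, constants written $C,c$ are independent of $R$, while those implicit in $\lesssim$ may depend on it.**

Let $P_\zeta$ be the multiplier in $v$ with symbol $\varphi(\xi/R-\zeta)$, so that $\int P_\zeta\,d\zeta=I$. We have
$$P_\zeta=\int\kappa_\zeta(v')\mathsf T_{v'}\,dv',\qquad|\kappa_\zeta(v')|=R^3|\check\varphi(Rv')|.\tag{3.1}$$
Thus $P_\zeta$ is bounded for $|\cdot|_j$, $|\cdot|_{D_j}$ and $|\cdot|_{D_j'}$, uniformly in $\zeta$ and $R$.

For $z=(k,\zeta)\in\mathbb Z^3\times\mathbb R^3$, write $f_z=P_\zeta f_k$ and $\int dz=\sum_k\int d\zeta$. Put $z_l=(l,0)$. Convolution with a Schwartz kernel gives Bernstein's inequality and its consequence:
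$$|(\nabla_v-iR\zeta)f_z|_j\lesssim|f_z|_j,\qquad\langle\zeta\rangle|f_z|_{j-3/2}\lesssim|f_z|_{D_j}\lesssim\langle\zeta\rangle|f_z|_j.\tag{3.2}$$
By Plancherel's theorem,
$$|\partial^\alpha P_\zeta\mu|_j\le C_{\alpha,j}\,e^{-|\zeta|^2/8}.\tag{3.3}$$

At time $t$ define
$$\tau=1+t/R,\qquad\eta=R\zeta+kt,\qquad y=\zeta+k\tau=\eta/R+k,\qquad\Lambda=R^{1/(1-s)}+|(k,\eta)|.$$
The pair $(k,\eta)$ is the symbol of $-i(\nabla_x,Y)$ on the packet. Both $\eta$ and $y$ are additive in $z$. Also $|k|+|y|\le3\Lambda\lesssim1+|k|+|y|$ and $|\zeta|\lesssim\tau\Lambda$.

The derivative $\partial^\sharp=\partial_t-R^{-1}k\cdot\nabla_\zeta$ annihilates $\eta$, $y$ and $\Lambda$. If $\partial_tf+v\cdot\nabla_xf=S$, a Fourier transform shows that $\partial^\sharp f_z+ik\cdot vf_z=S_z$. Hence
$$\partial^\sharp|f_z|_m^2=2\operatorname{Re}\langle S_z,f_z\rangle_m.\tag{3.4}$$

We will use the reconstruction formula
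$$\hat f_k(\xi)=\int_{|\zeta-\xi/R|\le1}\widehat{f_z}(\xi)\,d\zeta.\tag{3.5}$$
For integers $j\ge0$ and $\lambda\ge0$,
$$\int e^{2\lambda\Lambda^s}|f_z|_j^2\,dz\approx\|f^\sharp\|_{\lambda;j}^2,\tag{3.6}$$
with constants depending on $R$. Indeed, $\widehat{f^\sharp_k}(\xi)=\hat f_k(\xi-kt)$. Leibniz's rule and Fubini's theorem give "$\lesssim$", and differentiating (3.5) gives "$\gtrsim$".

## 4. The weight

Put
$$\sigma=\min\{s,\tfrac13\},\qquad\gamma=\frac{2\sigma}{1-\sigma}=1-3\beta\in(0,1],\qquad\theta=\min\{1,\tfrac32s\}>s.$$
We work on a finite interval $[0,T]$ with a truncation parameter $L\ge(2+T)^{2+2/s}$. The truncation only serves to make all norms finite for the solutions of Lemma 2. A number $\delta\in(0,1/2]$ will be fixed below.

### 4.1. A one-dimensional weight

For $r,u\ge0$, $q\in\mathbb R$ and integers $n\ge1$, set
$$\phi(r,q)=\frac r{(1+|q|)(1+|q|+r)},\qquad p_n(u)=\frac{u^\gamma}{n^{2+\gamma}}+\frac{u^\sigma}{n^{1+\sigma}}.$$
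The functions $\phi(\cdot,q)$ and $p_n$ are increasing and concave, and vanish at $0$. Also $\int\phi(r,q)\,dq=2\log(1+r)$. Comparing with an integral and using $\gamma/(2+\gamma)=\sigma$, we get
$$\sum_n\log(1+\delta p_n(u))\le C\delta^{1/3}u^\sigma.\tag{4.1}$$
For scalar $y$, let $r_n(y)=\delta p_n(\min\{1+|y|,L\})$ and
$$H(\tau,y)=\sum_{n\ge1}\int_{-\infty}^{|y|-n\tau}\phi(r_n(y),q)\,dq,\qquad\omega(\tau,y)=-\partial_\tau H=\sum_{n\ge1}n\,\phi(r_n(y),|y|-n\tau).$$

**Lemma 3.** *Let $\tau\ge1$ and $\Delta=|y-y'|$. With constants depending only on $s$:*

*(a) $0\le H(\tau,y)\le C\delta^{1/3}\min\{1+|y|,L\}^\sigma$.*

*(b) $|H(\tau,y)-H(\tau,y')|\le C\log(2+\Delta)+C\delta^{1/3}\Delta^\sigma$.*

*(c) $(1+|y|)|\partial_yH|\le H+C\tau^2$.*

*(d) $\omega(\tau,y)\le(1+\Delta)^3\omega(\tau,y')$.*

*Proof.* Part (a) is (4.1). Part (d) follows from $r_n(y)\le(1+\Delta)r_n(y')$, concavity in $r$, and $\phi(r,q)\le(1+|q-q'|)^2\phi(r,q')$.

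For $u\ge0$ put $\phi_n(u)=\phi(\delta p_n(1+u),u-n\tau)$. Call $n$ *near* $u$ if $|u-n\tau|\le\tau/2$, and *far* otherwise. Whenever $n\tau\ge u/2$, in particular for near $n$, we have $1+u\le3n\tau$. Then
$$p_n(1+u)\le p_n(3n\tau)\le6\tau/n\le18\tau^2/(1+u).\tag{4.2}$$
We claim that
$$\sum_{n\text{ far}}\phi_n(u)\le\frac C{1+u}.\tag{4.3}$$
Indeed, $\phi_n(u)\le p_n(1+u)(1+|u-n\tau|)^{-2}$. For $n\tau<u/2$, use $\sum_np_n(1+u)\le C(1+u)$. For the other far $n$, use (4.2) and $\sum_{\rm far}|u-n\tau|^{-2}\le C\tau^{-2}$.

For (c), take $y>0$. Differentiating the $r_n$ contributes at most $H/(1+y)$, because $(1+y)r_n'\le r_n$ and $r\partial_r\phi\le\phi$. Differentiating the endpoints contributes at most $\sum_n\phi_n(y)\le C\tau^2/(1+y)$, by (4.2) and (4.3).

For (b), we may assume $0\le y'\le y$. By subadditivity, replacing $r_n(y)$ by $r_n(y')$ in $H(\tau,y)$ costs at most $2\sum_n\log(1+\delta p_n(\Delta))$, which (4.1) bounds. The remaining difference is at most $\int_{y'}^y\sum_n\phi_n(u)\,du$. Its far part is at most $C\log(1+\Delta)$.

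If $\Delta\le\tau$, at most three $n$ are near some $u\in[y',y]$. Each contributes at most $2\log(1+\Delta)$, since $\phi\le(1+|q|)^{-1}$.

If $\Delta>\tau$, there are at most $3\Delta/\tau$ such $n$. Each contributes at most $2\log(1+\delta p_n(3n\tau))$, which decreases in $n$. The total is at most
$$2\sum_{n\le3\Delta/\tau}\log(1+\delta p_n(3n\tau))\le2\sum_n\log(1+\delta p_n(9\Delta)).$$
Apply (4.1) again. ∎

### 4.2. The full weight

For $z=(k,\zeta)$ let $\Lambda_L=\min\{\Lambda,L\}$ and
$$\chi_i=\frac{1+|y_i|}{1+|k|+|y|},\qquad G=\sum_{i=1}^3\chi_iH(\tau,y_i),\qquad\Gamma=\sum_{i=1}^3\chi_i\,\omega(\tau,y_i).$$
Then $\partial^\sharp G=-\Gamma/R$. With $\Delta=|k'|+|y'|$ we have
$$|\chi_i(z+z')-\chi_i(z)|\le\min\Big\{1,\frac{2\Delta}{1+|y_i|}\Big\}\le\Big(\frac{2\Delta}{1+|y_i|}\Big)^\sigma.$$
Put $\Delta_L=\min\{\Delta,L\}\le3\Lambda_L(z')$. Lemma 3(a),(b) give
$$0\le G\le C\delta^{1/3}\Lambda_L^s,\qquad|G(z+z')-G(z)|\le C\log(2+\Delta_L)+C\delta^{1/3}\Delta_L^s.\tag{4.4}$$
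When $\Delta>L$, the second bound follows from the first.

Let $K=100+200/\gamma$. With $C$ as in (4.4), fix $\delta$ so small that
$$3CK\delta^{1/3}\le\min\{(\theta-s)\lambda_1/2,\ (\lambda_0-\lambda_1)/3\}.$$
This choice does not depend on $R$. Define
$$\lambda(t)=\lambda_1+\frac{\lambda_0-\lambda_1}{3(1+t)},\qquad A=\Lambda^{12}e^{\lambda(t)\Lambda_L^s+KG},\qquad w=\max\Big\{1,\frac{\delta\tau^\gamma}{|k|^2(1+|\zeta|)}\Big\},$$
with $w=1$ for $k=0$. Finally, put
$$W=wA,\qquad\Omega=(1+t)^{-2}\Lambda_L^s+\Gamma.$$
The factor $w$ gives extra weight to the packets that are producing a density. The decay of $G$ pays for the growth of $w$.

**Lemma 4.** *The following hold on $[0,T]$.*

**(W0)** $\Lambda^{12}e^{\lambda_1\Lambda_L^s}\le W\lesssim e^{\lambda_0\Lambda^s}$.

**(W1)** $-\partial^\sharp\log W\gtrsim\Omega$. *For $k\ne0$ and $t'\le t$, with a constant depending on $k$,*
$$W(t,z_k)\lesssim_k\langle t-t'\rangle^{-4}\,W\big(t',k,k(t-t')/R\big).$$

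**(W2)** $\Omega(z)\lesssim\Lambda(z')^5\Omega(z+z')$. *For $l\ne0$,* $\ \Omega(z_l)\gtrsim1+\dfrac{\tau^\gamma}{|l|\,w(z_l)}$.

**(W3)** $W(k,\zeta+\zeta')\le Ce^{C|\zeta'|}W(k,\zeta)$, *with $C$ independent of $R$.*

**(W4)** *If $\Lambda(z'')\le\Lambda(z')$, then*
$$A(z'+z'')+A(z'')\lesssim A(z')\,e^{\theta\lambda\Lambda_L(z'')^s},$$
$$W(z'+z'')\lesssim(1+\min\{|\zeta'|,|\zeta''|\})\,\Lambda(z'')^{-10}\,W(z')W(z'').$$

**(W5)** *If $z=z'+z_l$, $l\ne0$ and $\Lambda(z_l)\le\Lambda(z')$, then*
$$W(z)+|\zeta|\,|W(z)-W(z')|\lesssim\Lambda(z_l)^{-4}W(z_l)W(z')\,\Omega(z)^{1/2}\Omega(z')^{1/2}.$$

*Proof.* Suppose $k\ne0$ and $|\zeta|\le\tau/2$. Choose $i$ with $n:=|k_i|\ge|k|/\sqrt3$. Then $|y_i|\ge n\tau/2$ and $|k|+|y|\le\frac52|k|\tau\le9|y_i|$, so $\chi_i\ge1/9$. Also $||y_i|-n\tau|\le|\zeta|$. If $n\tau\le L$, the $n$th term of $\omega$ gives
$$\Gamma\ge\frac n9\,\phi\Big(\frac\delta2\Big(\frac{\tau^\gamma}{n^2}+\frac1n\Big),|\zeta|\Big).\tag{4.5}$$
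On the set $\mathcal R=\{w>1\}$ we have $1+|\zeta|\le\tau/2$ and $|k|^2\le\tau$, so these bounds apply there.

*(W0).* On $\mathcal R$ we have $w\le\tau\le2|y|$. Now use (4.4) and the choice of $\delta$.

*(W1).* On $\mathcal R$, the first argument of $\phi$ in (4.5) is at least $(1+|\zeta|)/2$. Hence
$$\Gamma\ge\frac{|k|}{50(1+|\zeta|)},\qquad R|\partial^\sharp\log w|\le\frac1\tau+\frac{|k|}{1+|\zeta|}\le100\,\Gamma.$$
So, almost everywhere along each characteristic,
$$-\partial^\sharp\log W\ge|\lambda'(t)|\Lambda_L^s+\frac{200}{\gamma R}\Gamma.$$
This proves the first claim. In particular, $W$ decreases along characteristics.

For fixed $k$ and large $t$, the point $(k,k(t-t'')/R)$ lies in $\mathcal R$ at time $t''$ whenever $0\le t-t''\le c_{k,R}\,t^\gamma$. There the decay rate of $W$ is at least $(4/\gamma)|k|/(R+|k|(t-t''))$. Integrate this rate over $t-t''\le\min\{t-t',c_{k,R}t^\gamma\}$. Since $1+\min\{t-t',c_{k,R}t^\gamma\}\gtrsim_k\langle t-t'\rangle^\gamma$, the second claim follows. For bounded $t$, monotonicity suffices.

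*(W2).* The first claim follows from Lemma 3(d), from $\chi_i(z)\le(1+\Delta)^2\chi_i(z+z')$, and from $\Lambda_L(z)\le\Lambda(z')\Lambda_L(z+z')$.

For the second, note that $\tau^\gamma/(|l|w(z_l))\lesssim\min\{|l|,\tau^\gamma/|l|\}$. If $n\tau\le L$, then (4.5) gives $\Gamma(z_l)\gtrsim\min\{n,1+\tau^\gamma/n\}$, which suffices. Otherwise $|l|\ge(2+T)^{1+2/s}$, and then $\tau^\gamma/|l|\le1\le(1+t)^{-2}\Lambda_L(z_l)^s$.

*(W3).* Since $\Lambda\ge R^{1/(1-s)}$, the functions $\Lambda_L^s$ and $\log\Lambda$ are $1$-Lipschitz in $\zeta$. So is $\log w$. For $G$, use (4.4).

*(W4).* Let $z=z'+z''$. Then $\Lambda(z)\le2\Lambda(z')$ and
$$\Lambda_L(z)^s\le\Lambda_L(z')^s+s\Lambda_L(z'')^s.$$
The latter is trivial if $\Lambda(z')\ge L$, and follows from concavity otherwise. By (4.4), both $KG(z'')$ and $K|G(z)-G(z')|$ are at most $C+(\theta-s)\lambda_1\Lambda_L(z'')^s$. This proves the bound for $A$.

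Let $\kappa=1+\min\{|\zeta'|,|\zeta''|\}$. It remains to show that $w(z)\lesssim\kappa\Lambda(z'')^2w(z')$ when $w(z)>1$. Both $1+|\zeta'|$ and $1+|\zeta''|$ are at most $\kappa(1+|\zeta|)$. If $k'\ne0$, then
$$\frac{w(z)}{w(z')}\le\frac{|k'|^2(1+|\zeta'|)}{|k|^2(1+|\zeta|)}\le(1+|k''|)^2\kappa.$$
If $k'=0$, then $k''\neq0$. So $\tau\le|y''|+|\zeta''|$, and $w(z)\le(1+|y''|)\kappa$.

*(W5).* Write $\ell=\Lambda(z_l)\ge1+t$. By (W4) and (W0), $W(z)+W(z')\lesssim\ell^{-10}W(z_l)W(z')$. Since $\Lambda_L^s\le\ell^2\Omega$, it suffices to prove
$$|\zeta|\min\{1,|\log W(z)-\log W(z')|\}\lesssim\ell^4\Lambda_L(z)^{s/2}\Lambda_L(z')^{s/2}.$$
If $\Lambda(z')\le2\ell$, this follows from $|\zeta|\lesssim\tau\Lambda(z')\lesssim\ell^2$.

Otherwise $\Lambda\approx\Lambda(z')$ on the segment from $z'$ to $z$. Regard $A$ as a function of $(k,\eta)\in\mathbb R^6$. Lemma 3(a),(c) give
$$|\nabla_{k,\eta}(\chi_iH)|\lesssim\frac{H+(1+|y_i|)|\partial_yH|}{1+|k|+|y|},\qquad\text{hence}\qquad|\nabla_{k,\eta}\log A|\lesssim\frac{\tau^2\Lambda_L^s}\Lambda.$$
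The segment has length at most $\ell$. Thus $|\zeta||\log A(z)-\log A(z')|\lesssim\tau^3\ell\,\Lambda_L(z')^s$. Finally, $0\le|\zeta|\log w\le\tau$ everywhere. ∎

## 5. Weighted estimates

For any of the velocity norms $|\cdot|_\bullet$ of §2, put $\|f\|_{W,\bullet}^2=\int W^2|f_z|_\bullet^2\,dz$. Let $(f,g)_W=\operatorname{Re}\int W^2\langle f_z,g_z\rangle_m\,dz$. Define
$$\mathcal E[f]=\|f\|_{W,m}^2,\qquad\mathcal D[f]=\|f\|_{W,D_m}^2,\qquad\mathcal K[f]=\int\Omega W^2|f_z|_m^2\,dz,$$
$$\mathcal B[f]^2=\int\Lambda^{10}e^{2\theta\lambda\Lambda_L^s}(1+\tau^{-\gamma}|\zeta|)^2|f_z|_m^2\,dz,\qquad[f]=\sup_z\frac{W(z)|\hat f_k(R\zeta)|}{\langle\zeta\rangle}.$$
Note that $\Lambda^{-4}$ is bounded in $L^2(dz)$, uniformly in $t$.

Testing against $\langle v\rangle^{-4}e^{i\xi\cdot v}$ gives $|\hat\psi(\xi)|\le C\min\{|\psi|_2,\langle\xi\rangle|\psi|_{D_2'}\}$. With (3.5), (W2) and (W3), this yields
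$$\sup_\zeta\sum_kW(z)^2|\hat f_k(R\zeta)|^2\lesssim\mathcal E[f],\qquad\sum_{l\ne0}\Omega(z_l)W(z_l)^2|\rho_l[f]|^2\lesssim\mathcal K[f],\qquad[f]\lesssim\|f\|_{W,D_2'}.\tag{5.1}$$

**Lemma 5 (collisions).** *For $j\in\{2,m\}$,*
$$\|Q(g,f)\|_{W,D_j'}\lesssim\|g\|_{W,7}\big(\|f\|_{W,D_j}+\|f\|_{W,j}\big).\tag{5.2}$$
*If $R$ is large enough, then*
$$(\mathcal Lf,f)_W\le-c\,\mathcal D[f]+C_R\big(\mathcal K[f]+|f_0|_7^2\big),\tag{5.3}$$
*where $f_0$ is the $x$-average of $f$.*

*Proof.* Decompose $g$ and $f$ into packets. The term $Q(g_{z'},f_{z''})$ contributes to $Q(g,f)_z$ only if $k=k'+k''$ and $|\zeta-\zeta'-\zeta''|\le3$. In that case (W3) and (W4) give
$$W(z)\lesssim\langle\zeta'\rangle W(z')W(z'')\big(\Lambda(z')^{-10}+\Lambda(z'')^{-10}\big).$$
Lemma 1(b) cancels the factor $\langle\zeta'\rangle$. Young's convolution inequality then gives (5.2).

For (5.3), translation invariance and (3.1) give
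$$P_\zeta Q(g,\psi)-Q(g,P_\zeta\psi)=\int\kappa_\zeta(v')\,Q(\mathsf T_{v'}g-g,\mathsf T_{v'}\psi)\,dv'.$$
The function $\mathsf T_{v'}g-g$ has integral zero, and $|\mathsf T_{v'}g-g|_7\le C|v'|\langle v'\rangle^7|\nabla g|_7$. By Lemma 1(a), the commutator has $D_m'$ norm at most $CR^{-1}|\nabla g|_7|\psi|_{D_m}$.

Take $g=P_{\zeta'}\mu$ and $\psi=P_{\zeta''}f_k$. The commutator vanishes unless $|\zeta-\zeta''|\le|\zeta'|+3$. Integrating in $\zeta',\zeta''$ and using (3.3),
$$|P_\zeta Q(\mu,f_k)-Q(\mu,f_z)|_{D_m'}\le\frac CR\int e^{-c|\zeta-\zeta''|^2}|P_{\zeta''}f_k|_{D_m}\,d\zeta''.$$
Now (W3), Young's inequality and Lemma 1(c) give
$$(Q(\mu,f),f)_W\le-(c-C/R)\,\mathcal D[f]+C\|f\|_{W,7}^2,$$
with $c,C$ independent of $R$. **Fix $R\ge2C/c$.** From now on all constants may depend on $R$.

By (3.3) and (W0), all $W$-norms of $\mu$ are bounded. So (5.2) gives $|(Q(f,\mu),f)_W|\lesssim\|f\|_{W,7}\mathcal D[f]^{1/2}$. It remains to note that, for every $N\ge1$,
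$$\|f\|_{W,7}^2\le CN^{-2}\mathcal D[f]+C_N\big(\mathcal K[f]+|f_0|_7^2\big).$$
For $|\zeta|>N$ this is (3.2). For $|\zeta|\le N$ and $k\ne0$, (W2) gives $\Omega\ge c_N$. For $|\zeta|\le N$ and $k=0$, (W0) gives $W\le C_N$. Taking $N$ large proves (5.3). ∎

**Lemma 6 (the field).** *For real $f,g,u$,*
$$|(E[f]\cdot\nabla_vu,u)_W|\lesssim\mathcal K[f]^{1/2}\mathcal B[u]\,\mathcal K[u]^{1/2}+\mathcal E[f]^{1/2}\mathcal K[u],\tag{5.4}$$
$$|(E[u]\cdot\nabla_vg,u)_W|\lesssim\big(\mathcal B[g]+\|g\|_{\Lambda W,m}\big)\mathcal K[u],\tag{5.5}$$
$$[E[f]\cdot\nabla_vg]\lesssim\mathcal K[f]^{1/2}\mathcal E[g]^{1/2}.\tag{5.6}$$

*Proof.* We have $(E\cdot\nabla_vu)_z=\sum_lE_l\cdot\nabla_vu_{z'}$, where $z'=z-z_l$. By (3.2), $\nabla_vu_{z'}$ equals $iR\zeta u_{z'}$ up to an error of norm $O(|u_{z'}|_m)$. Since $E_{-l}=\bar E_l$, for each $\zeta$ the sum
$$\sum_{k,l}W(z)W(z')\,iR\zeta\cdot E_l\,\langle u_{z'},u_z\rangle_m$$
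is purely imaginary. Subtracting it bounds the left side of (5.4) by a constant times
$$\sum_{l\ne0}\int\frac{|\rho_l[f]|}{|l|}\Big(W(z)+|\zeta||W(z)-W(z')|\Big)|u_{z'}|_m\,W(z)|u_z|_m\,dz.$$
Where $\Lambda(z_l)\le\Lambda(z')$, (W5), Cauchy–Schwarz and (5.1) give the bound $\mathcal E[f]^{1/2}\mathcal K[u]$.

The region $\Lambda(z')<\Lambda(z_l)$ contains the echoes. We always have $(1+|\zeta|)w\le2\tau^\gamma(1+\tau^{-\gamma}|\zeta|)$. Put $B(z')=e^{\theta\lambda\Lambda_L(z')^s}(1+\tau^{-\gamma}|\zeta|)$. Then (W4) and (W2) give
$$\frac{\langle\zeta\rangle}{|l|}\big(W(z)+W(z')\big)\lesssim\frac{\tau^\gamma}{|l|w(z_l)}W(z_l)B(z')\lesssim\Omega(z_l)^{1/2}W(z_l)\cdot\Lambda(z')^3B(z')\cdot\Omega(z)^{1/2}.\tag{5.7}$$
The $\ell^1_{k'}L^2_\zeta$ norm of $\Lambda^3B|u_{z'}|_m$ is $O(\mathcal B[u])$. Young's inequality in $k$ and (5.1) now give the first term of (5.4).

For (5.5) we do not symmetrize, so the multiplier is $\langle\zeta\rangle W(z)$. In the echo region, use (5.7). In the other region, (W4) gives
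$$\langle\zeta\rangle W(z)\lesssim\Lambda(z_l)^{-9}W(z_l)\,\Lambda(z')W(z').$$
That region therefore contributes at most $C\langle t\rangle^{-2}\mathcal E[u]\|g\|_{\Lambda W,m}$, and $\langle t\rangle^{-2}\mathcal E\lesssim\mathcal K$.

For (5.6), (W4) gives $W(z)\lesssim W(z_l)W(z')$. Apply Cauchy–Schwarz in $l$, then (5.1) and $\Omega(z_l)\gtrsim1$. ∎

**Proposition 7.** *Let $u$ and $S$ be continuous on $[0,T]$ with values in every $H^n_m$, and suppose*
$$\partial_tu+v\cdot\nabla_xu+E[u]\cdot\nabla\mu=S.$$
*Then*
$$\mathcal E[u](t)+c\int_0^t\mathcal K[u]\le C\mathcal E[u](0)+2\int_0^t(S,u)_W+C\int_0^t[S]^2.$$

*Proof.* Because $L<\infty$, both $W$ and $\partial^\sharp W$ grow polynomially in $z$. So we may integrate (3.4) against $W^2$. By (W1),
$$\frac d{dt}\mathcal E+c\mathcal K\le2(S,u)_W+2|(E\cdot\nabla\mu,u)_W|.$$
Let $\alpha_k=W(z_k)|\rho_k[u]|$. By (3.3), (W2) and (W3), the last term is at most $C\mathcal K^{1/2}(\sum_{k\ne0}|k|^{-2}\alpha_k^2)^{1/2}$. Also $\sum_{k\ne0}\alpha_k^2\lesssim\mathcal K$ by (5.1). Hence, for a large fixed $k_0$,
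$$\frac d{dt}\mathcal E+\frac c2\mathcal K\le2(S,u)_W+C\sum_{0<|k|\le k_0}\alpha_k^2.\tag{5.8}$$

Fix $0<|k|\le k_0$. By Duhamel's formula, $\rho_k$ solves the Volterra equation in (F3) with source
$$\mathcal S(t)=\hat u_k(0,kt)+\int_0^t\hat S_k(t',k(t-t'))\,dt'.$$
The second part of (W1), together with (5.1), gives
$$W(t,z_k)|\mathcal S(t)|\lesssim\langle t\rangle^{-4}\mathcal E[u](0)^{1/2}+\int_0^t\langle t-t'\rangle^{-3}[S](t')\,dt'.$$
By (W1), (W4) and (W0), $W(t,z_k)\lesssim e^{\lambda_0|k(t-t')|^s}W(t',z_k)$ for $t'\le t$. Since $s<1$, the kernel in (F3) absorbs this factor. Young's inequality in time gives
$$\int_0^t\alpha_k^2\lesssim\mathcal E[u](0)+\int_0^t[S]^2.$$
Insert this in the integral of (5.8). ∎

## 6. Proof of the theorem

Let $h$ be the solution of Lemma 2 on an interval $[0,T]$. Functionals without an argument refer to $h$. Put
$$X(t)=\sup_{[0,t]}\mathcal E+\int_0^t(\mathcal K+\nu\mathcal D).$$
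This function is continuous, and $X(0)\lesssim\epsilon^2$ by (W0) and (3.6).

Fix $T'\le T$, and write $X=X(T')$ and $\bar\epsilon=\epsilon+X^{1/2}$. In §§6.1–6.3 we work on $[0,T']$ and assume that $\bar\epsilon$ is below a small fixed constant.

Since $h=\int e^{ik\cdot x}h_z\,dz$, $\rho_0=0$ and $L\ge T$, we obtain from (3.2), (W0) and (5.1)
$$\sup_x|h|_m+\langle t\rangle^{-5}\|h\|_{H^5_m}\lesssim\mathcal E^{1/2},\qquad\|(\rho,E)\|_{W^{1,\infty}}\lesssim e^{-\lambda_1t^s}\mathcal E^{1/2}.\tag{6.1}$$
Because $m\ge9$, we have $\|h\|_{W,7}^2\le\min\{\mathcal E,\mathcal D\}$. So (5.2) gives
$$\|Q(h,h)\|_{W,D_m'}\lesssim\mathcal E^{1/2}\mathcal D^{1/2},\qquad\|\mathcal Lh+Q(h,h)\|_{W,D_2'}\lesssim\mathcal D^{1/2}.\tag{6.2}$$

### 6.1. The spatial average

We claim that
$$\nu\int_0^{T'}|h_0|_7^2\lesssim\epsilon^2+X^2.\tag{6.3}$$
Assume $\nu>0$. The average solves $\partial_th_0=\nu\mathcal Lh_0+S_0$, where $S_0=\nu Q(h,h)_0-(E\cdot\nabla_vh)_0$.

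Let $\mathcal A=N\mathbf 1_{|v|\le N}$, with $N$ from Lemma 1(c) for $\mathcal L$ and $j=m$. Solve
$$\partial_tf^1=\nu(\mathcal L-\mathcal A)f^1+S_0,\quad f^1(0)=h_0(0);\qquad\partial_tf^2=\nu\mathcal Lf^2+\nu\mathcal Af^1,\quad f^2(0)=0.$$
By Lemma 1, Lions' theorem for parabolic variational problems applies to the first equation, with form norm $|\cdot|_m+|\cdot|_{D_m}$. By (F2) it applies to the second equation in $\mathcal H$. Uniqueness in the first, larger class gives $h_0=f^1+f^2$.

By Lemma 1(c), (6.1) and (6.2),
$$\frac d{dt}|f^1|_m^2+c\nu|f^1|_{D_m}^2\lesssim\nu\mathcal E\mathcal D+e^{-ct^s}\mathcal E\,|f^1|_m.$$
Thus $\nu\int|f^1|_{D_m}^2\lesssim\epsilon^2+X^2$. By (1.2),
$$\Big|\int(1,v,|v|^2)f^2\Big|\lesssim|f^1|_{D_m}+\|E\|_{L^2}^2.$$
Since $\mathcal A$ has compact support, (F2) gives
$$\frac d{dt}|f^2|_{\mathcal H}^2+c\nu|f^2|_*^2\lesssim\nu|f^1|_{D_m}^2+\nu\|E\|_{L^2}^4.$$
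Integrating proves (6.3).

### 6.2. Enhanced dissipation

For $9\le j\le M$, Lemma 1(a),(c) and (6.1) give
$$\frac d{dt}\|h\|_j^2+c\nu\|h\|_{D_j}^2\lesssim\bar\epsilon e^{-ct^s}(\|h\|_j+\|h\|_j^2)+\nu\|h\|_0^2.\tag{6.4}$$
Here the factor $\int g$ in Lemma 1(a) is $\rho$, which decays. Since $\|h\|_0^2\lesssim\mathcal D$, Grönwall's lemma yields $\|h\|_M\lesssim\bar\epsilon$.

Let $m_1=m+3J/2=(m+M)/2$. By interpolation and (3.6),
$$\int W|h_z|_{m_1}^2\,dz\lesssim\mathcal E^{1/2}\|h\|_M\lesssim\bar\epsilon^2.$$
Hence, by (W0),
$$\int\Lambda\,e^{\lambda_1\Lambda_L^s/2}|h_z|_{m_1}\,dz\lesssim\bar\epsilon,\qquad\sup_x\big(|h|_{m_1}+|\nabla_xh|_{m_1}+\langle t\rangle^{-1}|\nabla_vh|_{m_1}\big)\lesssim\bar\epsilon.\tag{6.5}$$

Let $f=\partial_{x_i}h$ and $t\ge1$. Let $\Pi$ be the multiplier in $v$ with symbol $\psi(\xi/t)$, where $\psi\in C_c^\infty(B(0,1/2))$ and $\psi(0)=1$. Its convolution formula gives $\|f-\Pi f\|_j\lesssim t^{-1}\|\nabla_vf\|_j$.

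Only packets with $k\ne0$ and $R|\zeta|\le t/2+R$ contribute to $\Pi f$. On these, $\Lambda_L\ge t/2$. So (6.5) gives, for $9\le j\le m_1$,
$$t\|f\|_{j-3/2}\lesssim\|f\|_{D_j}+\bar\epsilon e^{-ct^s}.\tag{6.6}$$

The function $f$ solves
$$\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf+\partial_{x_i}E\cdot\nabla_v(\mu+h)=\nu\big(\mathcal Lf+Q(h,f)+Q(f,h)\big).$$
By Lemma 1, (6.1) and (6.5),
$$\frac d{dt}\|f\|_j^2+c\nu\|f\|_{D_j}^2\lesssim\nu\|f\|_0^2+\nu\bar\epsilon\,\big(\|f\|_{D_j}+t\|f\|_7\big)\|f\|_{D_j}+\bar\epsilon^2e^{-ct^s}.$$
For $t\ge t_0$, with $t_0$ a large constant, (6.6) lets us absorb the first two terms on the right. Using (6.6) once more, we get for some $c_1>0$
$$\frac d{dt}\|f\|_j^2+3c_1\nu t^2\|f\|_{j-3/2}^2\lesssim\bar\epsilon^2e^{-ct^s}.$$
Now put
$$U=\sum_{n=0}^J\frac{(c_1\nu t^3)^n}{n!}\|f\|_{m_1-3n/2}^2.$$
The derivative of the $n$th coefficient is cancelled by the dissipation of the preceding term. Thus $U'\lesssim\bar\epsilon^2t^{3J}e^{-ct^s}$ for $t\ge t_0$. With (6.5) for $t\le t_0$, we conclude that
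$$\|\nabla_xh\|_m\lesssim\bar\epsilon\langle\nu t^3\rangle^{-J/2}.\tag{6.7}$$

### 6.3. Closing the estimate

We first show that
$$\mathcal B\lesssim\nu^{-\beta}\bar\epsilon.\tag{6.8}$$
If $s\ge1/3$, then $\gamma=1$ and $1+|\zeta|/\tau\lesssim\Lambda$. So $\mathcal B[u]\lesssim\mathcal E[u]^{1/2}$ for every $u$.

If $s<1/3$, then $2\theta\le1$, so $\Lambda^{12}e^{2\theta\lambda\Lambda_L^s}\le W$. We have $|\zeta|\le\Lambda$ for $k=0$, and $|\zeta|\lesssim\tau\Lambda$ in general. By Cauchy–Schwarz, (3.6), (6.7) and $J\ge2$,
$$\mathcal B^2\lesssim\mathcal E+\tau^{6\beta}\int_{k\ne0}W|h_z|_m^2\,dz\lesssim\mathcal E+\tau^{6\beta}\mathcal E^{1/2}\|\nabla_xh\|_m\lesssim\bar\epsilon^2\Big(1+\frac{\langle t\rangle^{6\beta}}{\langle\nu t^3\rangle}\Big).$$
Since $2\beta\le1$, this proves (6.8).

Apply Proposition 7 with $S=-E\cdot\nabla_vh+\nu\mathcal Lh+\nu Q(h,h)$. Lemmas 5 and 6, (5.1) and (6.2) give
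$$(S,h)_W\le C(\mathcal B+\mathcal E^{1/2}+\nu)\mathcal K-\nu(c-C\mathcal E^{1/2})\mathcal D+C\nu|h_0|_7^2,\qquad[S]^2\lesssim\mathcal E\mathcal K+\nu^2\mathcal D.$$
With (6.3) and (6.8), we obtain
$$X\le C_1\epsilon^2+C_1\big(\nu+\nu^{-\beta}(\epsilon+X^{1/2})\big)X,$$
where $C_1$ is independent of $T',T,L,\nu$.

Choose $\nu_0$ and $\epsilon_0$ small. Then $X(T')\le4C_1\epsilon^2$ implies $X(T')\le2C_1\epsilon^2$. By continuity,
$$X(T)\le2C_1\epsilon^2.\tag{6.9}$$
By (6.1) and Lemma 2, the solution is global. Let $L\to\infty$ in the lower bound of (W0). Then (3.6) and (5.1) give part 1.

The rate in part 2 is (6.7). If $\nu>0$, then (6.4) with $j=M$ shows that $\|h\|_m^2$ is integrable in time. By (6.4) with $j=m$, its derivative is bounded above by an integrable function. Hence $\|h\|_m\to0$.

### 6.4. The collisionless limit

Let $s\ge1/3$, and choose $\lambda_1<\lambda_2<\lambda_3<\lambda_0$. After decreasing $\epsilon_0$ and $\nu_0$, part 1 holds with radius $\lambda_3$ for both $h^\nu$ and $h^0$.

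Construct $W$ with $\lambda_2$ in place of $\lambda_0$. Then (6.9) holds for both solutions with this weight. Moreover $\|h^0\|_{\Lambda W,m}\lesssim\epsilon$, by (W0) and (3.6).

By (3.2) and duality, $|\psi_z|_m\lesssim\langle\zeta\rangle|\psi_z|_{D_m'}$. Together with Lemma 1(a), this gives
$$|P_\zeta Q(g_{z'},f_{z''})|_m\lesssim\langle\zeta\rangle\langle\zeta''\rangle|g_{z'}|_m|f_{z''}|_m.$$
For interacting packets,
$$\langle\zeta\rangle\langle\zeta''\rangle W(z)\lesssim\langle t\rangle^2\,\Lambda(z')^{-4}e^{\lambda_3\Lambda(z')^s}e^{\lambda_3\Lambda(z'')^s}.$$
So Young's inequality shows that $\mathcal Q=\mathcal Lh^\nu+Q(h^\nu,h^\nu)$ satisfies
$$[\mathcal Q]\lesssim\|\mathcal Q\|_{W,m}\lesssim\epsilon\langle t\rangle^2.$$

The difference $u=h^\nu-h^0$ vanishes at $t=0$. It solves the equation of Proposition 7 with
$$S=-E[h^\nu]\cdot\nabla_vu-E[u]\cdot\nabla_vh^0+\nu\mathcal Q.$$
Let $X_u=\sup_{[0,t]}\mathcal E[u]+\int_0^t\mathcal K[u]$. Lemma 6, the bound $\mathcal B\lesssim\mathcal E^{1/2}$ and (6.9) give
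$$X_u\lesssim\epsilon X_u+\epsilon\nu\langle t\rangle^3X_u^{1/2}+\epsilon^2\nu^2\langle t\rangle^5.$$
Hence $X_u^{1/2}\lesssim\epsilon\nu\langle t\rangle^3$. Letting $L\to\infty$ proves part 3. ∎
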